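# Transformerless network synthesis is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Circuits of resistors, inductors and capacitors form a structured cospan category, and the black-box functor sends each circuit to its terminal behavior. Describing the image of this functor is the classical problem of transformerless synthesis, which Bott and Duffin solved for two terminals in 1949. We prove that it is undecidable for 40 terminals. For a larger fixed number of terminals, no decidable class lies between the realizable behaviors and their limits. We also prove that no finite set of local transformations generates the equivalence of circuits.

## 1. Introduction

Baez and Courser [BC, §6.1] describe open circuits as structured cospans of labelled graphs. The black-box functor [BF, BCR] sends a circuit to the relation it imposes on potentials and currents at its terminals. We address two basic questions about this functor. Which behaviors come from circuits? Which equations explain when two circuits have the same behavior?

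### Definitions

A **network** is a finite multigraph with distinct **terminal** nodes $0,1,\dots,n$. Each edge is a resistor, capacitor or inductor, with admittance $c$, $cs$ or $c/s$ for a real $c>0$. Terminal $0$ is the **ground**. Components containing no terminal are ignored.

Let $L(s)$ be the weighted Laplacian. A function on the nodes has **terminal values** $c\in\mathbb R^n$ if it is $0$ at the ground and $c_i$ at terminal $i$. There is a unique potential $U(s)c$ with terminal values $c$ such that $L(s)U(s)c$ vanishes at the interior nodes. The currents at terminals $1,\dots,n$ are $Y(s)c$, where the **response** $Y$ is a symmetric matrix of rational functions. If $F$ has terminal values $c'$, then
$$F^{\mathsf T}L(s)U(s)c=c'^{\mathsf T}Y(s)c.\tag{1}$$

A matrix $Y$ is **realizable** if it is the response of a network. Equivalently, the corresponding relation on $n+1$ terminals is in the image of the black-box functor. It is **approximable** if there are responses $Y_k$ with $Y_k(s)\to Y(s)$ for every real $s>0$.

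### Previous results

- With two terminals, the realizable functions are exactly the rational positive-real functions (Brune [Br], Bott and Duffin [BD]).
- If ideal transformers are allowed, every symmetric rational positive-real matrix can be realized (see [Be]).
- Without transformers, Fialkow and Gerst [FG] characterized a single voltage transfer function of an RC network.
- At one fixed frequency, the responses with any number of terminals were characterized by Milton and Seppecher [MS], and by Rote [Ro] in the setting of Prasolov and Skopenkov [PS].
- The full frequency response has been characterized for elastodynamic networks in two and three dimensions [GMO].
- For resistors alone, the star–mesh rules give a confluent terminating rewriting system (Cockett, Kalra and Srinivasan [CKS]).

To my knowledge, neither a decision procedure nor an undecidability result was known for the full frequency response of multi-terminal RLC networks.

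### New results

**Theorem 1.** For each fixed number $n+1\ge40$ of terminals, no algorithm decides whether a matrix $Y\in\mathbb Q(s)^{n\times n}$ is realizable. The same holds for realizability by LC, RC or RL networks. No computable function of a realizable $Y$ bounds the size of its smallest realization.

With 40 terminals, realizability remains undecidable when $Y$ is promised to be symmetric, lossless, positive-real and approximable, with one fixed common denominator.

**Theorem 2.** There is an $n_0$ such that no decidable subset of $\mathbb Q(s)^{n_0\times n_0}$ contains every realizable matrix and contains only approximable matrices. In particular, approximability is undecidable.

Suppose a network is obtained by gluing an open circuit $X$ into a surrounding circuit. A **replacement** substitutes for $X$ an open RLC circuit $X'$ with the same black box. Its **size** is the larger of the numbers of nodes of $X$ and $X'$.

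**Theorem 3.** For every $M$, there are two LC networks with 25 terminals and the same response that are not connected by any sequence of replacements of size less than $M$.

Applying an equation inside composites and tensor products is a replacement. Thus black-box equivalence of RLC circuits has no finite equational axiomatization in the language of circuits, even if the axioms may have real parameters.

### The simulation theorem

All three results come from one construction. A **shape** consists of a dimension $d\ge1$ and a partition of $\{1,\dots,N\}$ into blocks. Let $\Delta$ be the set of probability vectors $y\in\mathbb R^N$ supported in a single block.

A **system** of this shape consists of a starting point $x_*\in[0,1]^d$ and vertices $v_1,\dots,v_N\in[0,1]^{2d}$. It defines the relation
$$\mathcal R=\Big\{\sum_p y_pv_p:y\in\Delta\Big\}\subseteq[0,1]^d\times[0,1]^d.$$
Every finite union of polytopes in $[0,1]^{2d}$ has this form. An **orbit** is an infinite sequence $x_0=x_*,x_1,\dots$ with $(x_t,x_{t+1})\in\mathcal R$ for all $t$.

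**Theorem 4.** Fix a shape and put $n=N+4d+14$. To each system one can associate an $n\times n$ matrix $Y$ such that:

1. $Y$ is realizable if and only if some orbit takes only finitely many values.
2. $Y$ is approximable if and only if an orbit exists.

LC networks suffice in both cases. The entries of $Y$ have a common denominator in $\mathbb Q[s]$ depending only on the shape. Their numerators are fixed polynomials over $\mathbb Q$ in $s$ and the coordinates of the system.

There are two difficulties. First, $Y$ must be written down without knowing the orbit. Section 3 pads any orbit so that its network has a response fixed in advance. Second, a realization may have arbitrary size and topology. Section 4 extracts an orbit from it using the Markov property of Dirichlet forms and a version of Kato's inequality.

## 2. The matrix

### States and transitions

A **state** is a point $\omega=(x,\tau,\sigma)$ of $\Omega=\mathbb R^d\times\mathbb R\times\mathbb R$. It is **live** if $\tau=0$. Its **position** is $\operatorname{pos}\omega=x+\sigma x_*$. The initial state $o=(0,0,1)$ is live and has position $x_*$.

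A **transition** is a point $(\omega,\omega',y,w)$ of the affine space
$$\Omega_0=\Omega\times\Omega\times\Big\{y\in\mathbb R^N:\sum_p y_p=1\Big\}\times\mathbb R.$$
We write $\omega'=(x',\tau',\sigma')$. A transition is **active** if $\tau=0$ and $w=1$. It is **valid** if $y\in\Delta$, $\tau'=0$ and $(\operatorname{pos}\omega,\operatorname{pos}\omega')=\sum_p y_pv_p$.

The matrix will force active transitions to be valid. Inactive transitions will serve as padding.

### Reference measures

Put
$$\Sigma=\{o\}\cup\big([0,1]^d\times\{0,1,2,3\}\times\{0\}\big),\qquad
\Gamma=\{0,\tfrac12,1\}^d\times\{1,2,3\}\times\{0\}.$$
Let $\Gamma'$ consist of the vertices and edge midpoints of the simplices making up $\Delta$, so $|\Gamma'|\le N^2$. Define
$$\varepsilon=\frac1{4\cdot3^{d+1}N^2},\qquad
\nu^\circ=\varepsilon\delta_o+(1-\varepsilon)\operatorname{Unif}(\Gamma),\qquad
\eta^\circ=\operatorname{Unif}(\Gamma'),$$
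$$\ell(\omega)=\frac12+\frac{\tau}{4(1-\varepsilon)}.$$
Then $\int\ell\,d\nu^\circ=1$, and $\frac12\le\ell\le2$ on $\Sigma$.

The supports of $\nu^\circ$ and $\eta^\circ$ affinely span $\Omega$ and $\{\sum y_p=1\}$ respectively. Let $(e_j)$ be an orthonormal basis of the affine functions in $L^2(\nu^\circ)$. Choose an integer $Q\ge1$ bounding $|\sum_je_j(\omega)e_j(\omega')|$ on $\Sigma\times\Sigma$, and also bounding the analogous kernel for $\eta^\circ$ on $\Delta\times\Delta$. Put $\kappa=1/(4Q^3)$.

Define a probability measure $\mu^\circ$ on $\Omega_0$ as follows. Draw $(\omega,\omega',y)$ from $\nu^\circ\otimes\nu^\circ\otimes\eta^\circ$. Then set $w=1$ with probability $\kappa\ell(\omega)$, and $w=0$ otherwise. The support of $\mu^\circ$ affinely spans $\Omega_0$.

### The operator

Let $H_0$ be the space of affine functions on $\Omega_0$, with the inner product of $L^2(\mu^\circ)$. Let $H_1,H_2$ be two copies of the affine functions on $\Omega$, with the inner product of $L^2(\nu^\circ)$. Put $H=H_0\oplus H_1\oplus H_2$, and write $1_a$ for the constant function $1$ in $H_a$.

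Define a self-adjoint operator $T$ on $H$ by its blocks $T_{ab}:H_b\to H_a$:
$$T_{01}f=f(\omega),\quad T_{02}f=f(\omega'),\quad T_{12}f=f,\quad T_{ba}=T_{ab}^*,\quad T_{aa}=0.$$
The first three blocks are isometries. Hence $\|T\|\le2$, and
$$T_{10}T_{01}=T_{20}T_{02}=I,\qquad T_{ab}1_b=1_a\ \ (a\ne b),\qquad T_{10}w=\kappa\ell.\tag{2}$$
Put $K=16(d+1)$, $\lambda=2K$ and $A=\lambda-T$. Thus $A$ is positive definite.

### The terminal functions

Let $\rho=1-w+\tau$. Let $D_1,\dots,D_{2d}$ be the coordinates of $(\operatorname{pos}\omega,\operatorname{pos}\omega')-\sum_p y_pv_p$. Set
$$\xi_j=\rho+D_j\quad(1\le j\le2d),\qquad
\xi_0=(2d+3)\rho-\sum_jD_j-\tau'.$$
Then
$$\tau'+\xi_0+\dots+\xi_{2d}=(4d+3)\rho.\tag{3}$$

The **listed functions** are as follows.

- In $H_0$: the functions $y_1,\dots,y_N,\ w,\ 1-w,\ \sigma,\ \sigma',\ \tau',\ \xi_0,\dots,\xi_{2d}$, and $K$ minus their sum.
- In each of $H_1,H_2$: the $d$ coordinates of $x$, the functions $\tau$ and $K\sigma$, and $K$ minus their sum.

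There are $(N+2d+7)+2(d+3)=n-1$ listed functions. Call them $f_1,\dots,f_{n-1}$, and put $f_n=1_0+1_1+1_2$. Define $B:\mathbb R^n\to H$ by $Bc=\sum c_if_i$. Finally, set
$$R_z=(z+A)^{-1},\qquad \Lambda(z)=\lambda I-B^*R_zB,\qquad Y(s)=\frac{\Lambda(s^2)}s.\tag{4}$$

The inner product and $A$ depend only on the shape and are rational in coordinates. The $f_i$ depend affinely on the system. This proves the assertions about the entries of $Y$ in Theorem 4, with denominator $s\det(s^2+A)$.

We need four facts about these functions.

**(F1)** The listed functions in $H_a$ span $H_a$ and sum to $K1_a$. So $B$ is onto, and
$$f_1+\dots+f_{n-1}-Kf_n=0.$$
To check spanning in $H_0$, use (3) to obtain $\rho$, then $\tau$ and the $D_j$, and then $x$ and $x'$.

**(F2)** We have $\langle w,1-w\rangle=0$, and $\langle y_p,y_q\rangle=0$ if $p,q$ lie in different blocks. In $H_1$, the function $K\sigma$ is orthogonal to every other listed function, because those all vanish at $o$.

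**(F3)** An active transition with $y\in\Delta$, at which all listed functions of $H_0$ are nonnegative, is valid. Indeed $\rho=0$, so (3) forces $\tau'=0$ and every $D_j=0$.

**(F4)** On $\Sigma$ and on $\Sigma\times\Sigma\times\Delta\times\{0,1\}$, the listed functions are nonnegative, except possibly the $\xi_j$ at invalid active transitions. This follows from $|D_j|\le1$, $\tau'\le3$ and $0\le\rho\le4$, together with $\rho\ge1$ at inactive transitions.

## 3. From orbits to networks

**Lemma 5 (padding).** Suppose the sequences $x_t\in[0,1]^d$ $(t\ge1)$ and $y^{(t)}\in\Delta$ $(t\ge0)$ take finitely many values. Put $\omega_0=o$ and $\omega_t=(x_t,0,0)$ for $t\ge1$. There are finitely supported probability measures $\nu$ on $\Sigma$ and $\mu$ on $\Sigma\times\Sigma\times\Delta\times\{0,1\}$ with these properties:

(a) They agree with $\nu^\circ$ and $\mu^\circ$ on polynomials of degree at most two.

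(b) Under $\mu$, both $\omega$ and $\omega'$ have law $\nu$. For $f\in H_0$, both $\mathbb E_\mu[f\mid\omega]$ and $\mathbb E_\mu[f\mid\omega']$ are affine.

(c) The live atoms of $\nu$ are exactly the $\omega_t$. The restriction of $\mu$ to active transitions is
$$\kappa\varepsilon\sum_{t\ge0}2^{-t-1}\delta_{(\omega_t,\omega_{t+1},y^{(t)},1)}.$$

*Proof.* Let
$$\gamma_*=\varepsilon\sum_{t\ge0}2^{-t-1}\delta_{(\omega_t,\omega_{t+1},y^{(t)})}.$$
This measure has finite support and mass $\varepsilon$. Call its three marginals $\alpha,\beta,\zeta$. Then $2\alpha=\varepsilon\delta_o+\beta$.

*Fixing the marginals.* Quadratic Lagrange interpolation in each coordinate gives a signed measure $\beta^\flat$ on $\Gamma$ that agrees with $\beta$ on quadratic polynomials. Its weights have absolute value at most $3\varepsilon$. Indeed, the Lagrange polynomials for the nodes $0,\frac12,1$ are bounded by $1$ on $[0,1]$, and those for $1,2,3$ take the values $3,-3,1$ at $0$.

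On a simplex, the quadratic interpolation weights are $y_p(2y_p-1)$ at vertices and $4y_py_q$ at midpoints. They give a signed measure $\zeta^\flat$ on $\Gamma'$ that agrees with $\zeta$ on quadratics and has weights of absolute value at most $\varepsilon$.

By the choice of $\varepsilon$, the measures $\nu^\circ-\beta^\flat$ and $\eta^\circ-\zeta^\flat$ are nonnegative. Put
$$\nu=\nu^\circ-\beta^\flat+\beta,\qquad \eta=\eta^\circ-\zeta^\flat+\zeta.$$
These probability measures agree with $\nu^\circ,\eta^\circ$ on quadratics. The live part of $\nu$ is $2\alpha$. Since $\ell=\frac12$ on live states, $\ell\nu-\alpha$ is nonnegative and has no live atoms. Therefore
$$\gamma=\gamma_*+(1-\varepsilon)^{-2}\,(\ell\nu-\alpha)\otimes(\nu-\beta)\otimes(\eta-\zeta)$$
is a probability measure with marginals $\ell\nu,\nu,\eta$. Its restriction to $\{\tau=0\}$ is $\gamma_*$.

*Cancelling the correlations.* Put $\chi=\nu\otimes\nu\otimes\eta$, whose support contains that of $\gamma$. Let $\Pi,\Pi'$ be the orthogonal projections onto the affine functions in $L^2(\nu),L^2(\eta)$. Their kernels are the ones used to define $Q$. The operator
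$$P=I\otimes\Pi\otimes\Pi'+\Pi\otimes I\otimes\Pi'-\Pi\otimes\Pi\otimes\Pi'$$
is the orthogonal projection of $L^2(\chi)$ onto the sum of the ranges of its first two terms.

Let $r=P(d\gamma/d\chi)$. The first two marginals of $\gamma$ have densities $\ell\le2$ and $1$, so
$$|r|\le2Q^2+Q^2+Q^3\le1/\kappa.$$
The signed measure $\gamma-r\chi$ annihilates the range of $P$. It also annihilates every function $g(y)$, because
$$\int g\,r\,d\chi=\int\Pi'g\,d\eta=\int g\,d\eta.$$
Hence
$$\mu=\kappa\gamma\otimes\delta_1+(1-\kappa r)\chi\otimes\delta_0$$
is a probability measure, and (c) holds.

Let $\tilde\mu$ be defined like $\mu^\circ$, using $\nu,\eta$ in place of $\nu^\circ,\eta^\circ$. It satisfies (a) and (b). So it suffices to show that $\mu$ and $\tilde\mu$ agree on all quadratics, and on all products $g(\omega)f$ and $g(\omega')f$ with $g$ arbitrary and $f\in H_0$.

Expand such a function, using $w^2=w$. Each term without $w$ lies in the range of $P$ or depends only on $y$. These terms agree because the $(\omega,\omega',y)$-marginal of $\mu$ is $\chi+\kappa(\gamma-r\chi)$. Each remaining term is $w$ times a function of just one of $\omega,\omega',y$. These terms agree because $\gamma$ and $\ell(\omega)\chi$ have the same three marginals. ∎

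**Proposition 6.** If an orbit takes finitely many values, then $Y$ is the response of an LC network. If any orbit exists, then $Y$ is a locally uniform limit of LC responses on $\operatorname{Re}s>0$.

*Proof.* Given an orbit, choose $y^{(t)}\in\Delta$ with $(x_t,x_{t+1})=\sum_p y^{(t)}_pv_p$, making the same choice whenever a pair repeats.

Suppose first that the orbit takes finitely many values, and apply Lemma 5. Take as interior nodes the disjoint union $V$ of $V_0=\operatorname{supp}\mu$ and two copies $V_1,V_2$ of $\operatorname{supp}\nu$. Write $m(v)$ for the mass of the node $v$.

Regard a function in $H_a$ as a function on $V_a$, extended by zero. By (a), this embeds $H$ isometrically in $L^2(V,m)$. By (c) and (F4), every $f_i$ is nonnegative on $V$.

Build an RC network as follows.

- Join each $v\in V$ to the ground by a capacitor of capacitance $m(v)$.
- Join $v=(\omega,\omega',y,w)\in V_0$ to $\omega\in V_1$ and to $\omega'\in V_2$, each with conductance $m(v)$.
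- Join the two copies of each state $\omega$ with conductance $\nu(\omega)$.
- Join each $v\in V$ to terminal $i$ with conductance $m(v)f_i(v)$.
- Add resistors to the ground so that the total conductance is $\lambda m(v)$ at each $v\in V$, and $\lambda$ at each terminal $i\ge1$.

Zero conductances are omitted. The last step is possible because the preceding totals are $(K+3)m(v)$ and at most $K$, respectively.

At frequency $z$, the interior block of the Laplacian is $\operatorname{diag}(m)(z+\lambda-\mathcal T)$, where
$$\begin{aligned}
(\mathcal TF)_0&=F_1(\omega)+F_2(\omega'),\\
(\mathcal TF)_1&=\mathbb E_\mu[F_0\mid\omega]+F_2,\\
(\mathcal TF)_2&=\mathbb E_\mu[F_0\mid\omega']+F_1.
\end{aligned}$$
The operator $\mathcal T$ is self-adjoint on $L^2(V,m)$, with norm at most $2$. By (b) it preserves $H$, and its restriction to $H$ is $T$. The response is the Schur complement
$$\lambda\delta_{ij}-\langle f_i,(z+\lambda-\mathcal T)^{-1}f_j\rangle=\Lambda(z)_{ij}.\tag{5}$$
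Replacing each conductance $c$ by an inductor of admittance $c/s$ gives the response $Y$.

For an arbitrary orbit, apply Lemma 5 to the sequences $x_{\min(t,J)}$ and $y^{(\min(t,J))}$. The invalid active transitions now have mass at most $2^{-J}$. At these transitions $\tau'=0$, so the negative parts of the $f_i$ sum to at most $4d$.

Build the same network with $f_i^+$ in place of $f_i$. This is possible since $K+3+4d\le\lambda$. Its response is the left side of (5) with positive parts inserted. As $J\to\infty$ we have $\|f_i^+-f_i\|\to0$, while the resolvent has norm at most $1/\operatorname{dist}(z,(-\infty,0])$. Taking $z=s^2$ gives the claimed convergence. ∎

## 4. From networks to orbits

**Proposition 7.** Suppose $Y$ is approximable. Then there is a compactly supported probability measure $\pi_1$ on $\Omega$ with the following property. If $S$ is the support of its restriction to live states, then $o\in S$, and each $\omega\in S$ has some $\omega'\in S$ with $(\operatorname{pos}\omega,\operatorname{pos}\omega')\in\mathcal R$.

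If $Y$ is realizable, $\pi_1$ can be taken finitely supported.

Propositions 6 and 7 together prove Theorem 4. The rest of this section proves Proposition 7.

### Step 1. Reduction to two kinds of elements

Suppose first that a network realizes $Y$. Let $L_R$ be the Laplacian of its resistors. Since $Y$ is odd and symmetric, (1) gives
$$0=Y(s)+Y(-s)=2\,U(-s)^{\mathsf T}L_RU(s).$$
For imaginary $s$, the matrix $U(-s)$ is the complex conjugate of $U(s)$. As $L_R$ is positive semidefinite, $L_RU(s)=0$ identically. Replacing each resistor by an inductor therefore changes neither $U$ nor $Y$.

In the approximate case we can also remove the resistors. For $s>0$,
$$1=\frac2\pi\int_0^\infty\frac{s}{s^2+a^2}\,da,$$
and $s/(s^2+a^2)$ is the admittance of an inductor and a capacitor in series. Riemann sums thus approximate a resistor by LC networks, uniformly on compact subsets of $(0,\infty)$. The response depends continuously on positive edge admittances. So we may replace the $k$th network by an LC network whose response is within $1/k$ of it on $[1/k,k]$.

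An LC network has Laplacian $(G+s^2C)/s$, where $G$ and $C$ are Laplacians with nonnegative weights. From now on we use the variable $z=s^2$. We have networks with Laplacians $G_k+zC_k$, potentials $U_k(z)$, and responses $\Lambda_k(z)\to\Lambda(z)$ for all $z>0$. In the realizable case, take a constant sequence.

### Step 2. The limiting energy forms

Let $\mathcal F$ be the space of sequences $F=(F_k)$ of real functions on the nodes for which $F_k^{\mathsf T}(G_k+C_k)F_k$ is bounded. Let $\mathcal F_0$ be the subspace vanishing at all terminals. Taking limits along a fixed nonprincipal ultrafilter, define
$$E(F,F')=\lim_k F_k^{\mathsf T}(G_k+C_k)F'_k,\qquad E_C(F,F')=\lim_k F_k^{\mathsf T}C_kF'_k.$$
Write $E(F)=E(F,F)$, and similarly for $E_C$. Then $0\le E_C(F)\le E(F)$.

Call $F$ **null** if $E(F)=0$, and **flat** if $E_C(F)=0$. By Cauchy–Schwarz, null elements are orthogonal to everything for both forms, and flat elements are so for $E_C$.

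The spaces $\mathcal F$ and $\mathcal F_0$ are closed under pointwise lattice operations. Laplacians have nonpositive off-diagonal entries, so both forms have the Markov property:
$$F,F'\ge0,\quad FF'=0\quad\Longrightarrow\quad E(F,F')\le0,\quad E_C(F,F')\le0.\tag{6}$$
In particular $E(F)\ge E(F^+)+E(F^-)$ and $E(F^-,F)\le-E(F^-)$, and likewise for $E_C$.

We need a version of Kato's inequality. For $F,u\in\mathcal F$ with $F\ge0$, and for $M>0$,
$$E(F,u^+)\le E\big(\min(F,Mu^+),u\big)+\frac{E(F)}{4M}.\tag{7}$$
To prove it, write $F=F_1+F_2$ with $F_1=\min(F,Mu^+)$ and $F_2=(F-Mu^+)^+$. Since $F_1u^-=0$, (6) gives $E(F_1,u^+)\le E(F_1,u)$. It also gives $E(F_2,F-Mu^+)\ge E(F_2)$. Hence
$$M\,E(F_2,u^+)\le E(F_2,F)-E(F_2)\le E(F)/4,$$
which proves (7).

### Step 3. The response determines the energies

Write $U(z)c\in\mathcal F$ for the sequence $(U_k(z)c)$. By (1), if $F\in\mathcal F$ has terminal values $c'$, then
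$$E(F,U(z)c)+(z-1)E_C(F,U(z)c)=c'^{\mathsf T}\Lambda(z)c.\tag{8}$$
Take $F=U(z')c'$, exchange the roles of the two potentials, and subtract. For $z\ne z'$, the resolvent identity gives
$$E_C(U(z')c',U(z)c)=\langle R_{z'}Bc',R_zBc\rangle.\tag{9}$$

This also holds for $z=z'$. Indeed, by Dirichlet's principle $c^{\mathsf T}\Lambda_k(z)c$ is concave in $z$, and its derivative is the $C_k$-energy of $U_k(z)c$. When concave functions converge pointwise to a differentiable function, their derivatives converge. Now polarize.

Associate to $U(z)c$ the vector $(c,R_zBc)\in\mathbb R^n\oplus H$. By (8) and (9), the forms $E_C$ and $E$ on these potentials agree with the following bilinear forms on the associated vectors $(c',f')$ and $(c,f)$:
$$\langle f',f\rangle,\qquad
\lambda\,c'\!\cdot c-\langle Bc',f\rangle-\langle f',Bc\rangle+\langle f',(A+1)f\rangle.$$

The associated vectors span $\mathbb R^n\oplus H$, because $B$ is onto and $R_z-R_{z'}$ is invertible for $z\ne z'$. Choose a basis from among them and send each basis vector to its potential. This defines a linear map
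$$(c,f)\longmapsto hc+\Phi f\in\mathcal F$$
that preserves both forms. Here $hc=\sum c_ih_i$ has terminal values $c$, and $\Phi f\in\mathcal F_0$. The agreement of the forms shows that
$$U(z)c-hc-\Phi R_zBc\ \text{ is null},\tag{10}$$
and that
$$E_C(hc)=0,\qquad E(h_i,h_j)=\lambda\delta_{ij},\qquad E_C(\Phi f,\Phi g)=\langle f,g\rangle.\tag{11}$$

Now take $F\in\mathcal F_0$ in (8) and substitute (10). Letting $z\to\infty$ gives
$$E(F,hc)=-E_C(F,\Phi Bc).\tag{12}$$
Taking $z=1$ then gives $E(F,\Phi R_1Bc)=E_C(F,\Phi Bc)$. Since $B$ is onto,
$$E(F,\Phi f)=E_C(F,\Phi(A+1)f)\qquad(F\in\mathcal F_0,\ f\in H).\tag{13}$$

### Step 4. Positivity

We first show that $(hc)^+-h(c^+)$ is null for every $c$. Put $r_\pm=(hc)^\pm-h(c^\pm)$. These are flat elements of $\mathcal F_0$, so by (12) they are $E$-orthogonal to every $h_i$. Thus
$$\lambda|c|^2=E(hc)\ge E((hc)^+)+E((hc)^-)=\lambda|c|^2+E(r_+)+E(r_-),$$
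which proves the claim.

Changing the $h_i$ by null elements of $\mathcal F_0$ preserves (10)–(13). So we may first replace every $h_i$ by $h_i^+$. Applying the claim again, we may then simultaneously replace every $h_i$ by $(h_i-\sum_{j\ne i}h_j)^+$. The $h_i$ are now nonnegative, with pairwise disjoint supports.

We next prove
$$E_C(F,\Phi f_i)\ge0\qquad\text{for all }F\in\mathcal F_0\text{ with }F\ge0.\tag{14}$$
Let $F_1=\min(F,Mh_i)\in\mathcal F_0$. For $j\ne i$, both $E(F_1,h_j)$ and $E(Mh_i-F_1,h_j)$ are nonpositive by (6). Their sum is zero by (11), so $E(F_1,h_j)=0$.

By (F1), the kernel of $B$ contains a vector $c$ with no zero coordinate. Equation (12) gives $E(F_1,hc)=0$, and hence $E(F_1,h_i)=0$. Now (7) gives $E(F,h_i)\le E(F)/(4M)$. Let $M\to\infty$ and use (12) to obtain (14).

Finally, let $b$ be a nonnegative combination of the $f_i$. Then
$$(\Phi b)^-\ \text{ is null}.\tag{15}$$
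Indeed, for $F=(\Phi b)^-$ we have $0\le E_C(F,\Phi b)\le-E_C(F)$, so $F$ is flat. Then (13) gives $0=E(F,\Phi b)\le-E(F)$.

### Step 5. Measures on states and transitions

For $g\in H$, write $\hat g(\theta)=\langle g,\theta\rangle$. Let $\mathcal P$ be the vector lattice of functions on $H$ generated by the $\hat g$. Its members are positively homogeneous. By the lattice Stone–Weierstrass theorem, their restrictions are dense in the continuous functions on the unit sphere.

For a node $v$ of the $k$th network, define $\theta_k(v)\in H$ by $\langle f,\theta_k(v)\rangle=(\Phi f)_k(v)$. For $\psi\in\mathcal P$, the sequence $\psi\circ\theta=(\psi\circ\theta_k)$ lies in $\mathcal F_0$.

By (14), the functional $\psi\mapsto E_C(\psi\circ\theta,\Phi f_i)$ is positive. It is bounded because $\mathcal P$ contains a function strictly positive on the sphere. The $f_i$ span $H$, so the Riesz representation theorem gives signed measures $m_f$ on the sphere, linear in $f\in H$, with
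$$\int\psi\,dm_f=E_C(\psi\circ\theta,\Phi f),\qquad m_{f_i}\ge0,\qquad\int\hat g\,dm_f=\langle f,g\rangle.\tag{16}$$

By (15), every $\hat f_j$ is nonnegative almost everywhere for every $m_{f_i}$. Consequently,
$$\langle f_i,f_j\rangle=0\quad\Longrightarrow\quad\hat f_j=0\ \text{ almost everywhere for }m_{f_i}.\tag{17}$$
In particular, for $f\in H_a$, the measure $m_f$ is concentrated on the compact set
$$\Theta_a=\{\theta\in H_a:|\theta|=1,\ \hat f_j(\theta)\ge0\text{ for all }j\}.$$

By (F1), $\hat1_a>0$ on $\Theta_a$. For $\theta\in\Theta_a$, the functional $g\mapsto\hat g(\theta)/\hat1_a(\theta)$ on $H_a$ is evaluation at a unique point $p(\theta)$. This point is a transition if $a=0$ and a state otherwise.

Let $\pi_a$ be the image of $\hat1_a\,m_{1_a}$ under $p$. It is a compactly supported probability measure, and the listed functions of $H_a$ are nonnegative on its support. Moreover,
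$$\int g^+\,d\pi_a=\int\hat g^+\,dm_{1_a}\qquad(g\in H_a).\tag{18}$$

We have $m_{1_0}=m_w+m_{1-w}=\sum_pm_{y_p}$. Thus (F2) and (17) give
$$w\in\{0,1\}\ \text{ and }\ y\in\Delta\quad\text{on }\operatorname{supp}\pi_0.\tag{19}$$
For $\sigma\in H_1$, they also give $p(\theta)=o$ almost everywhere for $m_\sigma$. Since $m_{1_1}\ge m_\sigma$ by (F1),
$$\pi_1(\{o\})\ge\int\hat1_1\,dm_\sigma=\langle1_1,\sigma\rangle=\varepsilon.\tag{20}$$

### Step 6. A Jensen inequality

We claim that for $a\ne b$ and $g\in H_a$,
$$\int(T_{ba}g)^+\,d\pi_b\le\int g^+\,d\pi_a.\tag{21}$$

Put $u=(\lambda+1)g+T_{ba}g$. Since $A+1=\lambda+1-T$, the $H_b$-component of $(A+1)u$ is zero. So $m_{(A+1)u}$ is concentrated where $\hat1_b=0$.

Apply (7) to $F=(\Phi1_b)^+$ and $\Phi u$. By (13) and (16), the first term on the right is
$$\int\min(\hat1_b^+,M\hat u^+)\,dm_{(A+1)u}=0.$$
By (15), $F$ differs from $\Phi1_b$ by a null element. Letting $M\to\infty$ and using (13) again, we obtain
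$$\int\hat u^+\,dm_{(A+1)1_b}\le0.$$
By (2), $(A+1)1_b=(\lambda+1)1_b-1_a-1_c$, where $c$ is the third index. By (18), the last integral therefore equals
$$(\lambda+1)\int(T_{ba}g)^+\,d\pi_b-(\lambda+1)\int g^+\,d\pi_a.$$
This proves (21).

Apply (21) to $g-t1_a$, and use $e^x=\int_{\mathbb R}(x-t)^+e^t\,dt$. This gives
$$\int e^{T_{ba}g}\,d\pi_b\le\int e^g\,d\pi_a.\tag{22}$$

### Step 7. Extracting the orbit

Let $f$ be an affine function on $\Omega$. Applying (22) in both directions and using (2), we get
$$\int e^{f(\omega)}d\pi_0=\int e^f\,d\pi_1=\int e^f\,d\pi_2=\int e^{f(\omega')}d\pi_0.$$
Exponentials determine compactly supported measures. Hence both $\omega$ and $\omega'$ have law $\pi_1$ under $\pi_0$.

Next, (22) and (2) show that the function
$$t\longmapsto\int e^{f(\omega)+tw}\,d\pi_0-\int e^{f+t\kappa\ell}\,d\pi_1$$
is nonnegative on $\mathbb R$. It vanishes at $0$, so its derivative vanishes there. Thus the $\omega$-marginal of $w\pi_0$ is $\kappa\ell\pi_1$.

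Let $\pi_{\rm act}$ be the restriction of $\pi_0$ to active transitions. By (19), its $\omega$-marginal is $\kappa/2$ times the live part of $\pi_1$. By compactness, every $\omega\in S$ is the first coordinate of a transition in $\operatorname{supp}\pi_{\rm act}$.

Every such transition is valid, by (19) and (F3). The $\omega'$-marginal of $\pi_{\rm act}$ is therefore concentrated on live states. It is also at most $\pi_1$, so its support lies in $S$. Thus every point of $S$ has a successor in $S$. By (20), $o\in S$.

Finally, for a constant sequence of networks, (16) reads
$$\int\psi\,dm_f=\sum_{v\text{ interior}}\psi(\theta(v))\,(C\Phi f)(v).\tag{23}$$
All the measures are then finitely supported. This proves Proposition 7 and Theorem 4. ∎

## 5. Proofs of the main theorems

The encodings of computation by affine maps below are standard; compare Paterson [Pa] and Koiran, Cosnard and Garzon [KCG].

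### Proof of Theorem 1

Neary [Ne] proved that the following problem is undecidable. Given five pairs of words $(u_i,u_i')$, is there a nonempty sequence of indices with $u_{i_1}\cdots u_{i_k}=u'_{i_1}\cdots u'_{i_k}$? We may assume that the alphabet is $\{1,2\}$ and that no pair consists of two empty words.

Encode a word $u=a_1\cdots a_l$ by
$$[u]=\sum_{j=1}^l a_j5^{\,j-l-1}\in[0,\tfrac12).$$
This encoding is injective, and $[uv]=[v]+5^{-|v|}[u]$. Define
$$\phi_i(x,x')=\big([u_i]+5^{-|u_i|}x,\ [u'_i]+5^{-|u'_i|}x'\big).$$

Let $\mathcal R$ be the union of the graphs of the five maps $\phi_i$ over the triangle with vertices $(0,0),(1,0),(0,1)$, and the graph of the identity over the diagonal of $[0,1]^2$. The triangle contains every pair of codes. This shape has $d=2$ and $N=5\cdot3+2=17$, so $n+1=40$.

Start at $x_*=([u_i],[u_i'])$. If a solution begins with $i$, then some orbit reaches the diagonal and stays there. Conversely, an orbit that never meets the diagonal encodes pairs of words of strictly increasing total length, so it takes infinitely many values. An orbit that does meet the diagonal gives a solution at its first visit.

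By Theorem 4, the instance has a solution if and only if one of five computable matrices is realizable. So realizability with 40 terminals is undecidable.

Iterating $\phi_1$ always gives an orbit. By Proposition 6, each of these matrices is a locally uniform limit of responses on the right half-plane, and so is positive-real. Each is also symmetric and odd, hence lossless. They share one denominator.

For more terminals, add zero rows and columns. This preserves realizability in both directions: one can add isolated terminals, or identify the extra terminals with the ground.

Theorem 4 also covers LC networks. Relabelling edges shows that $\Lambda(s^2)/s$ is LC-realizable exactly when $\Lambda(s)$ is RC-realizable, and exactly when $\Lambda(1/s)$ is RL-realizable.

Finally, realizability with at most a given number of elements is decidable by Tarski's decision procedure for real closed fields [Ta]. A computable size bound would therefore make realizability decidable. ∎

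### Proof of Theorem 2

Fix two disjoint recursively enumerable sets that no decidable set separates. By the universality of register machines [Mi], there is one machine that accepts every input in the first set and rejects every input in the second. Its other instructions either increment a register, or test a register for zero and decrement it if it is nonzero.

Label the instructions by distinct rationals $q\in[0,1]$. Encode a configuration with register contents $k_1,\dots,k_r$ as $(q,2^{-k_1},\dots,2^{-k_r})$. An increment halves a coordinate. The zero branch of a test applies where the coordinate is $1$. The other branch applies where it lies in $[0,\frac12]$, and doubles it. Each of these also sets the next instruction label.

Let the accepting instruction act as the identity, and give the rejecting instruction no successor. The resulting relation is a finite union of graphs of affine maps on boxes. It therefore has a fixed shape, which determines $n_0$.

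An accepted input has an orbit taking finitely many values, so its matrix is realizable. A rejected input has no orbit, so its matrix is not approximable. A decidable class as in the theorem would separate the two sets. ∎

### Proof of Theorem 3

Assume $M\ge2$. Take $d=1$ and $x_*=0$, and measure coordinates in units of $1/(2M)$. Let $\mathcal R$ consist of the three segments
$$[(0,1),(0,2)],\qquad[(1,3),(2M-2,2M)],\qquad[(2M-1,1),(2M,2)].$$
Here $N=6$, so there are 25 terminals.

One orbit enters the odd cycle $1,3,\dots,2M-1$, and another enters the even cycle $2,4,\dots,2M$. Each point of these cycles has exactly one successor. Proposition 6 gives two networks $\mathcal N_{\rm odd}$ and $\mathcal N_{\rm even}$, both with response $Y$.

Consider any realization of $Y$. For a single network, null elements of $\mathcal F_0$ given by constant sequences are zero, so (10) is an equality. Hence $\theta(v)$ is determined by the potentials at $v$. By (14), the weights $(C\Phi1_1)(v)$ in (23) are nonnegative.

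Say that an interior node $v$ **carries** the state $p(\theta(v)/|\theta(v)|)$ if $\theta(v)\ne0$ and its weight is positive. The atoms of $\pi_1$ are exactly the carried states. What a node carries depends only on its incident elements and on the potentials at the node and its neighbors.

Call the realization **odd** if some node carries a live state whose position is on the odd cycle. In the networks of Proposition 6, $\Phi$ is the embedding $H\subseteq L^2(V,m)$, and so $\pi_1=\nu$. Thus $\mathcal N_{\rm odd}$ is odd and $\mathcal N_{\rm even}$ is not.

By Proposition 7, an odd realization carries live states at all $M$ positions of the odd cycle, necessarily at distinct nodes. In a replacement of size less than $M$, one of these nodes lies outside the replaced circuit and its interface.

The two pieces have the same black box, so the potentials and currents in the surrounding circuit extend to solutions of the new network. The chosen node keeps its incident elements, its potentials and those of its neighbors. Some incident capacitor has nonzero current, so the node still lies in a component containing a terminal. It therefore carries the same state.

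Thus replacements of size less than $M$ preserve oddness, and they cannot connect the two networks. ∎

## 6. Two consequences

**Corollary 8.** With 22 terminals, there is a finite-dimensional space of rational matrices in which neither the realizable nor the approximable matrices form a semialgebraic set.

*Proof.* Take $d=1$. Let $\mathcal R$ consist of the segment from $(0,0)$ to $(\frac12,1)$ and the point $(1,1)$, so $N=3$. An orbit exists exactly when $x_*\in\{0,1,\frac12,\frac14,\dots\}$, and it then takes finitely many values. This set is not semialgebraic, while $x_*\mapsto Y$ is a polynomial map. ∎

The classical problem is often stated for an **$m$-port**. This is a network with $m$ ordered pairs of distinct nodes, called ports, whose arrangement is not prescribed. Its impedance matrix sends port currents to port voltages.

**Corollary 9.** It is undecidable whether a $780\times780$ matrix over $\mathbb Q(s)$ is the impedance matrix of a transformerless RLC multiport.

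*Proof.* Take $n=39$ and $Y$ as in the proof of Theorem 1. It is invertible because $sY(s)\to\lambda I$ as $s\to\infty$. Let $W$ have as its 780 columns the vectors $e_i$ and $e_i-e_j$ for $i<j$. Put $Z=W^{\mathsf T}Y^{-1}W$. A realization of $Y$, with a port between every pair of terminals, has impedance $Z$.

Conversely, suppose a multiport has impedance $Z$. Let $(p_i,q_i)$ be the port indexed by $e_i$, and put $d_i=\delta_{p_i}-\delta_{q_i}$. At $s=1$, a vector of port currents in $\ker W$ dissipates no power. It therefore injects zero net current at every node. So $d_i-d_j$ is the difference of the indicators of the two nodes of the port indexed by $e_i-e_j$.

It follows that $d_i\cdot d_j=1$ for $i\ne j$, so exactly one of $p_i=p_j$ and $q_i=q_j$ holds. Pairwise intersecting edges of a bipartite graph form a star. Hence either all the $p_i$ coincide or all the $q_i$ coincide. Take the common node as the ground and the other ends as terminals. The resulting network has response $Y$. ∎

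## 7. What remains open

Realizability is decidable for two terminals and undecidable for 40 or more. The cases from 3 to 39 are not settled here, and the constant 40 has not been optimized. Theorem 2 concerns approximation to arbitrary accuracy, rather than within a prescribed tolerance. Theorem 3 does not exclude axiom families of unbounded size, such as the star–mesh family for resistors.
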